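# Sharp growth of periodic orbits for conservative surface homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Batoréo proved that a strongly non-degenerate symplectomorphism of a surface of genus $g\ge2$, isotopic to the identity, with irrational flux and more than $2g-2$ fixed points, has periodic orbits of every large prime period. We determine the optimal growth rate, under much weaker hypotheses. If a non-wandering homeomorphism isotopic to the identity has one non-fixed periodic point, then it has at least $c\,\varphi(n)$ orbits of minimal period $n$ for *every* large $n$, where $\varphi$ is Euler's function. For area-preserving homeomorphisms, an excess of contractible fixed points forces this many contractible orbits. In every isotopy class, the number of periodic orbits is finite or grows at least quadratically. Smooth, strongly non-degenerate examples with any prescribed flux show that these orders of growth are optimal.

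## 1. Introduction

Let $S$ be a closed connected oriented surface of genus $g$, and let $f$ be a homeomorphism of $S$. Write $P_n(f)\in\mathbb N\cup\{\infty\}$ for the number of orbits of minimal period $n$, and set $N_n=P_1+\dots+P_n$.

Suppose an isotopy from the identity to $f$ is given. A periodic orbit is *contractible* if its trajectory is a null-homotopic loop, and $P_n^0(f)$ counts these orbits.

We call $f$ *non-wandering* if every non-empty open set meets one of its forward images. We call it *area-preserving* if it preserves a finite Borel measure of full support; such maps are non-wandering. A diffeomorphism is *strongly non-degenerate* if all fixed points of all its iterates are non-degenerate.

### Previous results

- Batoréo [Ba] proved the theorem quoted in the abstract. It gives $N_n\gtrsim n/\log n$. She also constructed examples with exactly $2g-2$ periodic points.
- Atallah, Batoréo and Ferreira [ABF] removed the flux and non-degeneracy assumptions for symplectic diffeomorphisms. They count contractible fixed points by the rank of local Floer homology, which on a surface is the absolute value of the fixed point index. If the count exceeds $2g-2$, they obtain one contractible orbit of each large prime period.
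- Le Calvez [LC4] treated orientation-preserving non-wandering homeomorphisms in genus $g\ge2$. Either the periods are unbounded, or some iterate fixes all periodic points and is isotopic to the identity relative to them. No iterate is needed if $f$ is isotopic to the identity. The Hamiltonian case goes back to [FH, LC2].
- Area-preserving maps with rational rotation direction were treated by Prasad [Pr] and by Guihéneuf, Le Calvez and Passeggi [GLP]. The latter obtain whole intervals of rotation numbers. Families of periodic orbits are also known when two rotation vectors intersect (Lellouch [Le]), and near a fixed point of index one and zero rotation (Yan [Ya]).
- Sharp growth is known in genus zero. Liu, Wang and Yan [LWY] proved quadratic growth, and bounds of order $\varphi(n)$, for area-preserving annulus maps; see also Albach [Al]. Neumann [Ne] had treated twist maps and had given an annulus example with $P_n=O(\varphi(n))$.

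### New results

**Theorem A.** *Let $g\ge2$ and let $f$ be a non-wandering homeomorphism isotopic to the identity. Exactly one of the following holds.*

1. *Every periodic point is fixed, and $f$ is isotopic to the identity relative to $\operatorname{Fix}(f)$.*
2. *$\liminf_{n\to\infty}P_n(f)/\varphi(n)>0$.*

*In particular, the set of minimal periods is either $\{1\}$ or cofinite.*

**Theorem B.** *Let $g\ge1$ and let $f$ be the time-one map of an isotopy starting at the identity. Then $\liminf P^0_n(f)/\varphi(n)>0$ in each of the following cases.*

(a) *$f$ is non-wandering and has a contractible periodic point that is not fixed.*

(b) *$f$ is area-preserving, its set $\operatorname{Fix}_0(f)$ of contractible fixed points is finite, and*
$$\sum_{x\in \operatorname{Fix}_0(f)}|\operatorname{ind}(f,x)|>2g-2 .$$

**Theorem C.** *Let $f$ be a non-wandering homeomorphism of $S$, in any genus and any isotopy class. If $f$ has infinitely many periodic points, then $\liminf N_n(f)/n^2>0$.*

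**Corollary.** *A strongly non-degenerate symplectomorphism of a surface of genus $g\ge2$, in any isotopy class, either has exactly $2g-2$ periodic points or satisfies $\liminf N_n/n^2>0$.*

**Theorem D.** *For every area form on $S$ and every $a\in H^1(S;\mathbb R)$, there is a smooth symplectic isotopy of flux $a$ whose time-one map $f$ is strongly non-degenerate, has an elliptic contractible fixed point, and satisfies*
$$0<\liminf P_n(f)/\varphi(n)\le\limsup P_n(f)/\varphi(n)<\infty .$$

Theorem B(b) improves the fixed point criterion of [Ba] and [ABF] in three ways. Homeomorphisms replace diffeomorphisms. All large periods replace large primes. The growth rate $n^2$ replaces $n/\log n$.

Theorems A and C are sharp quantitative forms of Le Calvez's theorem, and they need neither a flux hypothesis nor an invariant area. Theorem D is a closed-surface counterpart of Neumann's example. It shows that none of these orders of growth can be improved.

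Some area-preserving cases of Theorems A and B could also be derived from [GLP, Le, Ya] together with Lemma 2 below. Our proofs do not use the main theorems of those works.

**Sources of the methods.** The study of lifts of a loop disjoint from its image in §4 follows the strategy of [LS, LC4]. The crossing arguments are versions of the forcing lemma of Le Calvez and Tal [LT]. Lemma 1 is a variant of the fixed point criterion in [LC4, §2.5].

## 2. Tools

### 2.1 Quoted results

Iterates of a non-wandering map are non-wandering, and its recurrent points form a dense $G_\delta$ [LC4, §2.3].

A closed or finitely punctured surface of negative Euler characteristic is given a complete hyperbolic metric of finite area, with universal cover $\mathbb H$. Lifts of homeomorphisms extend to $\overline{\mathbb H}=\mathbb H\cup\partial\mathbb H$, and the boundary values do not change along a lifted isotopy.

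We use the following theorems.

**(T1) Brouwer.** An orientation-preserving homeomorphism of the plane that has a periodic point has a fixed point.

**(T2) Poincaré–Birkhoff** ([Fr, LC1]; see the statements in [LWY, §2.2] and [GLP, §2.2]). Consider a homeomorphism of an open or closed annulus, isotopic to the identity, with a lift $\tilde f$ and deck generator $T$. A recurrent point with lift $z$ has rotation number $\nu\in[-\infty,\infty]$ if $p_j/n_j\to\nu$ whenever $n_j\to\infty$ and $T^{-p_j}\tilde f^{n_j}z\to z$.

Suppose that two recurrent points have rotation numbers $\nu_1<\nu_2$, and that every essential simple loop in the interior meets its image. Then $T^{-p}\tilde f^q$ has a fixed point for every reduced $p/q\in(\nu_1,\nu_2)$.

**(T3) Maximal isotopies** [BCL, LC1]. Every isotopy from the identity to $f$ is homotopic to a *maximal* one $(f_t)$, which has the following properties. Let $X=\bigcap_t\operatorname{Fix}(f_t)$ and let $M$ be a component of $S\setminus X$. The lift $\tilde f$ to the universal cover of $M$ determined by the isotopy has no fixed point. Moreover, $M$ has an oriented foliation $\mathcal F$ such that each point $z$ of the cover is joined to $\tilde fz$ by a path crossing the lifted leaves transversally from right to left.

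**(T4) Local index** ([LC3], [LR, Appendix B]). Suppose in (T3) that $g\ge1$, that $X$ is finite, and that $x\in X$ is an isolated fixed point of $f$. Suppose some neighbourhood of $x$ contains no closed leaf and no leaf going from $x$ to $x$. Then either $x$ is a sink or source, so that $\mathcal F$ is topologically radial near $x$, or $x$ is a generalized saddle and $\operatorname{ind}(f,x)=\operatorname{ind}(\mathcal F,x)\le0$.

**(T5) Nielsen–Thurston theory** [FM, Bo, JG]. A *multitwist* is a product of non-zero powers of Dehn twists about disjoint, essential, non-peripheral, pairwise non-isotopic curves. Its isotopy class determines these curves up to isotopy.

Let $h$ preserve the orientation and a finite set $P$ with $\chi(S\setminus P)<0$. The class of $h$ relative to $P$ has finite order, or has a power that is a non-trivial multitwist, or has a pseudo-Anosov component. In the first case the class contains a homeomorphism of finite order. In the last case $N_n(h)$ grows at least exponentially, because the regular interior periodic orbits of that component persist under isotopy relative to $P$.

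**(T6) Counting fractions** ([Ne]; [LWY, §2.1]). A bounded interval $J$ contains $(|J|+o(1))\varphi(n)$ reduced fractions with denominator $n$. Also $\sum_{j\le n}\varphi(j)\sim3n^2/\pi^2$.

### 2.2 A planar fixed point lemma

A *half-plane* is a closed side of a properly embedded line in the plane. Pairwise disjoint half-planes have a cyclic order at infinity, which we consider up to reversal. If $H_1,H_2,H_3,H_4$ are in this cyclic order, then every path-connected set containing $H_1\cup H_3$ meets every path-connected set containing $H_2\cup H_4$.

**Lemma 1.** *Let $A',A''$ be disjoint half-planes. Let $B',B''$ be disjoint half-planes, each meeting both $A'$ and $A''$. Let $\psi$ be a homeomorphism of the plane such that*

- (R1) *$\psi(A'\cup A'')$ is disjoint from $A'\cup A''$;*
- (R2) *$\psi(B'\cup B'')$ is disjoint from $A'\cup A''\cup B'\cup B''$;*
- (R3) *$A',\psi B',A'',\psi B''$ are in this cyclic order.*

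*Then $\psi$ has a fixed point.*

*Proof.* Each of $B',B''$ contains an arc crossing the strip between $A'$ and $A''$. By the Schoenflies theorem, there are coordinates $(u,v)$ in which $A'=\{v\le0\}$, $A''=\{v\ge1\}$, and these two arcs are the vertical sides of $[0,1]^2$.

By (R2), each of the connected unbounded sets $\psi B'$, $\psi B''$ lies in $(-\infty,0)\times(0,1)$ or in $(1,\infty)\times(0,1)$. By (R3), they lie in different ones. So the first coordinate of $\psi(z)-z$ has constant and opposite signs on the two vertical sides.

By (R1), the second coordinate is positive on the bottom side and negative on the top side. The Poincaré–Miranda theorem gives a zero. ∎

### 2.3 Rich classes

Let $M=S\setminus Y$, with $Y$ finite (possibly empty) and $\chi(M)<0$. Suppose $f$ is isotopic to the identity relative to $Y$. The corresponding lift $\tilde f$ to $\mathbb H$ commutes with $\pi_1(M)$ and fixes $\partial\mathbb H$ pointwise.

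Let $T\in\pi_1(M)$ be primitive, that is, non-trivial and not a proper power. We call $T$

- *realized* if $\tilde f^qz=T^pz$ for some $z\in\mathbb H$ and $p,q\ge1$;
- *rich* if, for some non-empty open interval $J$, the map $T^{-p}\tilde f^n$ has a periodic point in $\mathbb H$ for every reduced $p/n\in J$.

**Lemma 2.** *If $T$ is rich, there is $c>0$ such that for all large $n$, at least $c\,\varphi(n)$ orbits of minimal period $n$ have trajectories freely homotopic to powers of $T$.*

*Proof.* Shrink $J$ so that it is bounded and $0\notin J$. Let $p/n\in J$ be reduced. By (T1), there is $z$ with $\tilde f^nz=T^pz$.

Let $d$ be the minimal period of the projection of $z$, and write $\tilde f^dz=Vz$ with $V\in\pi_1(M)$. Then $V^{n/d}=T^p$. The centralizer of $T^p$ is $\langle T\rangle$, so $V$ is a power of $T$ and $n/d$ divides $p$. Hence $d=n$.

Distinct exponents $p$ of the same sign give non-conjugate elements $T^p$, and therefore distinct orbits. Now apply (T6). ∎

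**Lemma 3.** *Let $\hat f$ be the map induced on the annulus $\mathbb H/T$. Suppose $\hat f$ has a recurrent point with non-zero rotation number, as it does when $T$ is realized. If $T$ is not rich, then some essential simple loop in $\mathbb H/T$ is disjoint from its image.*

*Proof.* The annulus $(\overline{\mathbb H}\setminus\operatorname{Fix}T)/T$ has one or two boundary circles. They consist of fixed points of rotation number $0$. Attach open collars, extend the map by the identity, and apply (T2). A loop disjoint from its image cannot meet the collars or these circles. ∎

## 3. Contractible orbits: proof of Theorem B

Fix a maximal isotopy homotopic to the given one, and let $X$ be its fixed set.

**Proposition 4.** *Let $g\ge1$ and let $f$ be non-wandering. If some contractible periodic point lies outside $X$, then $\liminf P_n^0(f)/\varphi(n)>0$.*

*Proof.* By (T3) and (T1), the closed trajectory of this point is essential in $S\setminus X$.

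Take a compact connected subsurface of $S\setminus X$ containing the trajectory, and add to it all complementary discs that miss $X$. Let $Y$ consist of one point of $X$ from each remaining complementary disc. The subsurface is $\pi_1$-injective in $M=S\setminus Y$, so the trajectory is essential in $M$. In particular $Y\ne\emptyset$ and $\chi(M)<0$.

The trajectory represents a positive power of a primitive realized element $T\in\pi_1(M)$. Since $\pi_1(S)$ is torsion-free, $T$ is trivial in $\pi_1(S)$. By Lemmas 2 and 3, it suffices to prove:

$(*)$ *If $T$ is trivial in $\pi_1(S)$, every essential simple loop in $\mathbb H/T$ meets its image.*

Suppose $\hat\gamma$ is disjoint from its image. We may take it smooth. One closed side $\Omega$ of $\hat\gamma$ satisfies $\hat f(\Omega)\subset\operatorname{int}\Omega$.

The projection $\gamma$ of $\hat\gamma$ is null-homologous in $S$. So there is a locally constant function $w:S\setminus\gamma\to\mathbb Z$ whose increment along a path is the intersection number of that path with $\gamma$. Apply this to the path $t\mapsto f_t(z)$ and compute upstairs. For a suitable orientation of $\gamma$, and for $z,f(z)\in M\setminus\gamma$,
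$$w(fz)-w(z)=\sum_{\hat z\mapsto z}\big(1_\Omega(\hat f\hat z)-1_\Omega(\hat z)\big)\ge0 .$$
The inequality is strict on a non-empty open set. By Baire's theorem, this set contains a recurrent point whose orbit avoids $\gamma$. This is impossible, because $w$ is locally constant. ∎

Theorem B(a) follows at once.

### Proof of Theorem B(b)

By Proposition 4, it suffices to find a contractible periodic point outside $X$. So we may assume that $X=\operatorname{Fix}_0(f)$. Put $M=S\setminus X$, and take $\tilde f$ and $\mathcal F$ from (T3). Each lifted leaf is a properly embedded line, and $\tilde f$ maps its closed left side into its open left side.

The indices of the contractible fixed points add up to $2-2g$, by homotopy invariance of the index of a Nielsen class. The hypothesis therefore gives $x\in X$ of positive index.

A closed leaf near $x$, or a small leaf from $x$ to $x$, would bound a region mapped strictly into itself by $f$ or $f^{-1}$. This would create wandering points. So, by (T4), $x$ is a sink or a source.

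**The basin of $x$.** Lift a small transverse circle around $x$ to a line $\Gamma:\mathbb R\to\mathbb H$ that crosses leaves from right to left. Parametrize it so that $\Gamma(\theta+1)=T\Gamma(\theta)$, where $T$ is primitive in $\pi_1(M)$ and trivial in $\pi_1(S)$.

Let $\phi_\theta$ be the leaf through $\Gamma(\theta)$, and let $W=\bigcup_\theta\phi_\theta$. This set is open and connected. It contains a half-plane $H_0$ bounded by $\Gamma$, and $\theta$ is a continuous function on it. Each leaf of $\mathcal F$ meets the small circle at most once, so $W/T$ embeds in $M$ and has finite area.

Let $Z^+$ and $Z^-$ be the sets of points whose forward, respectively backward, orbit stays in $W$. By finiteness of the area of $W/T$, they are invariant and equal up to null sets.

**Case 1: $Z^+$ has positive area.** The function $\theta\circ\tilde f-\theta$ is positive on $Z^+/T$. By the theorems of Poincaré and Birkhoff, some recurrent point of $\hat f$ has rotation number in $(0,\infty]$. Lemma 3 and $(*)$ show that $T$ is rich, and Lemma 2 finishes the proof.

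**Case 2: $Z^+$ and $Z^-$ are null.** The components of $\mathbb H\setminus W$ are half-planes bounded by leaves. Call a component an *entrance* if it is the right side of its boundary leaf, and an *exit* otherwise. Entrances are backward invariant, and exits are forward invariant.

Cutting the cyclic order at $H_0$ orders the components linearly, in the direction of $\Gamma$. This order is $T$-invariant. For a component $H$, put
$$\theta(H)=\sup\{\theta: H\text{ lies to the left of }\phi_\theta\}\in[-\infty,\infty].$$
Then $\theta(TH)=\theta(H)+1$, and $\theta(H)<\theta(H')$ implies $H<H'$. For an entrance $A$ and an exit $B$, we also have
$$B<T^dA\quad\text{for all large }d.\tag{1}$$
To see this, join $A$ and $B$ to $\Gamma$ by compact arcs through $W$. For large $d$, the $T^d$-image of the first arc misses the second arc and ends further along $\Gamma$.

For an entrance $A$ and an exit $B$, write $A\to B$ if $\tilde f^nA$ meets $B$ for some $n\ge0$. It then does so for all larger $n$.

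*Step 1: every $\theta_0\in\mathbb R$ lies in a bounded interval $(\theta(A),\theta(B))$ with $A\to B$.*

Let $z=\Gamma(\theta_0)$. By (T3), for small $\delta>0$ the point $\tilde f^{-1}z$ is strictly right of $\phi_{\theta_0-\delta}$, and $\tilde fz$ is strictly left of $\phi_{\theta_0+\delta}$. The same holds for a nearby point outside $Z^+\cup Z^-$. Its orbit goes from an entrance $A$ to an exit $B$ with $\theta(A)<\theta_0<\theta(B)$. By (1), $\theta(B)\le\theta(A)+d$ for some $d$, so both numbers are finite.

*Step 2: concatenation.* Finitely many of these intervals, together with their integer translates, cover $\mathbb R$. Discard repetitions and intervals contained in others. We obtain pairs $A_i\to B_i$, $i\in\mathbb Z$, such that $\theta(A_i)$ and $\theta(B_i)$ are strictly increasing and
$$\theta(A_{i+1})<\theta(B_i),\qquad (A_{i+m},B_{i+m})=(TA_i,TB_i)\ \text{ for some }m\ge1.$$

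We show by induction that $A_0\to B_j$ for all $j\ge0$. Suppose $A_0\to B_j$. For large $n$, the sets
$$\tilde f^nA_0\cup B_j\qquad\text{and}\qquad A_{j+1}\cup\tilde f^{-n}B_{j+1}$$
are path-connected. They meet, because $A_0<A_{j+1}<B_j<B_{j+1}$.

The invariance of entrances and exits shows that $\tilde f^nA_0$ misses $A_{j+1}$, and that $B_j$ misses $\tilde f^{-n}B_{j+1}$. Also $B_j$ misses $A_{j+1}$. Hence $\tilde f^nA_0$ meets $\tilde f^{-n}B_{j+1}$, which completes the induction.

*Step 3: a periodic point.* Put $A=A_0$, $B=B_0$ and $V=T^d$, with $d$ as in (1). Then
$$\cdots<A<B<VA<VB<V^2A<\cdots.$$
By Step 2, we can choose $n\ge1$ such that $\tilde f^nA$ meets $VB$, $V^2B$ and $V^3B$. Apply Lemma 1 with
$$A'=\tilde f^nA,\quad A''=\tilde f^nVA,\quad B'=V^2B,\quad B''=V^3B,\quad \psi=V^{-2}\tilde f^n .$$

The set $\psi(A'\cup A'')=\tilde f^{2n}(V^{-2}A\cup V^{-1}A)$ misses $\tilde f^{2n}(A\cup VA)\supset A'\cup A''$. This is (R1).

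The quadruple $(A',\psi B',A'',\psi B'')$ is the image of $(A,B,VA,VB)$ under $\tilde f^n$. Moreover $\psi B'\subset B$ and $\psi B''\subset VB$. This gives (R2) and (R3).

A fixed point of $\psi$ projects to a periodic point in $M$ that is contractible in $S$. ∎

## 4. Maps isotopic to a multitwist

Let $P\subset S$ be finite and non-empty, with $M=S\setminus P$ hyperbolic, and let $G=\pi_1(M)$. Let $h$ be a non-wandering homeomorphism isotopic relative to $P$ to a non-trivial multitwist. Let $\hat G$ be the group of all lifts to $\mathbb H$ of powers of $h$. A lift of $h^t$ has *degree* $t$.

Let $c$ be one of the twist curves, taken geodesic. Let $\ell$ be a lift of $c$, let $T$ generate its stabilizer in $G$, and let $F$ be a lift of $h$ commuting with $T$. The group $\hat G$ permutes the lifts of $c$ through its action on their endpoints. The stabilizer of $\ell$ is $\langle T,F\rangle\cong\mathbb Z^2$.

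**Proposition 5.** *At least one of the following holds.*

(I) *There is a non-empty open interval $J$ such that, for every reduced $p/q\in J$, the map $T^{-p}F^q$ has a fixed point in $\mathbb H$, and its only periodic points on $\partial\mathbb H$ are the ends of $\ell$.*

(II) *There are $U\in G$ and $N\ge1$ such that $T^{-a}F^NU$ has a fixed point in $\mathbb H$ for two consecutive integers $a$. The element $U$ has non-zero algebraic intersection with $c$. It maps one of the two closed arcs of $\partial\mathbb H$ bounded by the ends of $\ell$ into its interior.*

*Proof.* The statement is unchanged if we replace $T$ by $T^{-1}$, or $F$ by $T^jF$.

On the closed annulus $(\overline{\mathbb H}\setminus\partial\ell)/T$, the lift $F$ has integer rotation numbers on the two boundary circles. Their difference is, up to sign, the non-zero exponent of the twist about $c$. If every essential simple loop in the interior meets its image, (T2) gives (I).

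Otherwise there is a $T$-invariant line $\lambda$, within some distance $d$ of $\ell$, with $F\lambda\cap\lambda=\emptyset$. We prove (II).

Name the closed sides of $\lambda$ as $L$ and $R$, so that $FL\subset\operatorname{int}L$. Let $\partial^+\ell$ and $\partial^-\ell$ be their respective closed arcs at infinity. Identify the interior of each arc with $\mathbb R$, so that $T$ acts by $s\mapsto s+1$. After the replacements allowed above, there is an integer $k\ge1$ such that, for all $n$,
$$|F^n(s)-s|<1\ \text{ on }\operatorname{int}\partial^-\ell,\qquad |F^n(s)-s-kn|<1\ \text{ on }\operatorname{int}\partial^+\ell.\tag{2}$$

For a lift $m$ of $c$ and $t\in\mathbb Z$, choose $H\in\hat G$ of degree $t$ with $H\ell=m$, and put
$$L_m^t=HL,\qquad R_m^t=HR,\qquad \partial^\pm m=H\partial^\pm\ell .$$
These sets do not depend on the choice of $H$, and the arcs do not depend on $t$. As $t$ increases, $L_m^t$ decreases and $R^t_m$ increases.

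Write $m<m'$ if $\partial^-m\cap\partial^+m'=\emptyset$. This is a $\hat G$-invariant partial order. Choose $d_0$ so that two lifts separated by at least $d_0$ other lifts are at distance greater than $2d$. Write $m\ll m'$ if $m<m'$ and at least $d_0$ lifts separate them. This relation is also $\hat G$-invariant.

**Step 1: disjointness.** For all $s,t\in\mathbb Z$:

- (D1) if $\partial^+m\cap\partial^+m'=\emptyset$, then $L_m^s\cap L_{m'}^t=\emptyset$;
- (D2) if $\partial^-m\cap\partial^-m'=\emptyset$, then $R_m^s\cap R_{m'}^t=\emptyset$;
- (D3) if $m\ll m'$ and $s\le t$, then $R_m^s\cap L_{m'}^t=\emptyset$.

By monotonicity and $\hat G$-invariance, it suffices to treat $s=t=0$. Then (D3) follows from the choice of $d_0$.

For (D1), let $E$ be the union of the sets $L^0_m\cap L^0_{m'}$ over all pairs with disjoint plus arcs. Each such set lies within distance $d$ of both $m$ and $m'$. So the union is locally finite, and $E$ projects to a compact set $K\subset M$.

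Since $FE\subset\operatorname{int}E$, we have $hK\subset\operatorname{int}K$. The open set $\operatorname{int}K\setminus hK$ is wandering, hence empty. So $hK$ is both open and compact in the connected non-compact surface $M$, and $K=\emptyset$. The proof of (D2) is the same, with $h^{-1}$ in place of $h$.

**Step 2: an orbit crossing many lifts.** Say that $z$ *crosses* $m$ if $z\in R_m^r\cap L_m^{-r}$ for large $r$. By (D1) and (D2), the lifts crossed by a given point are totally ordered by $<$.

Choose $z\in\operatorname{int}L\setminus FL$ with recurrent projection. There are elements $H_j\in\hat G$ of distinct degrees $t_j$ with $H_jz\in L\setminus FL$. For $m_j=H_j^{-1}\ell$, we get
$$z\in L_{m_j}^{-t_j}\setminus L_{m_j}^{1-t_j}.$$
So the $m_j$ are distinct, and $z$ crosses all of them. After translating $z$ by an element of $G$, we may assume that it crosses lifts
$$\ell_{-1}<\ell<\ell_1\ll\ell_2 .$$
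Fix $r\ge1$ such that the half-planes $A=R^r_{\ell_{-1}}$ and $B=L^{-r}_{\ell_2}$ both contain $z$.

Choose $U\in G$ with $U\ell_1=\ell$. Then $U\partial^-\ell\subset\operatorname{int}\partial^-\ell$.

Every lift $m$ separating $\ell$ from $\ell_1$ satisfies $\ell<m<\ell_1$. Otherwise (D1) and (D2) would give $z\notin L_m^0\cup R_m^0=\mathbb H$. So a path from just before $\ell$ to the corresponding point just before $U^{-1}\ell=\ell_1$ has non-zero signed intersection with the lifts of $c$. Thus $U$ has non-zero algebraic intersection with $c$.

The arcs $\partial^+\ell_1$ and $T\partial^+\ell_1$ are translates of each other in $\mathbb R$ with distinct, unlinked endpoints, so they are disjoint. Hence $B\cap TB=\emptyset$ and $UT\partial^+\ell_1\subset\operatorname{int}\partial^-\ell$.

Choose an integer $C$ such that the six arcs
$$\partial^-\ell_{-1},\quad T\partial^-\ell_{-1},\quad U\partial^-\ell,\quad UT\partial^+\ell_1,\quad \partial^+\ell_2,\quad T\partial^+\ell_2$$
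have coordinates in $(-C+1,C-1)$. The first four lie in $\partial^-\ell$, and the last two lie in $\partial^+\ell$.

**Step 3: using the twist.** Fix $n\ge2r$ with $kn\ge8C+1$, and put $A_i=T^{-i}F^nA$. We claim that $A_i$ meets both $B$ and $TB$ whenever $2C\le i\le kn-2C$.

Let $j\in\{0,1\}$. By (2), the arc of $A_i$ precedes that of $T^jA$ in $\partial^-\ell$. The arc of $T^{-i}F^nB$ follows that of $T^jB$ in $\partial^+\ell$. So the path-connected sets
$$A_i\cup T^{-i}F^nB\qquad\text{and}\qquad T^jA\cup T^jB$$
are linked at infinity, and they must meet.

By (D2), $A_i$ misses $T^jA$. By (D1), $T^{-i}F^nB$ misses $T^jB$. By (D3) and $r\le n-r$, it also misses $T^jA$. Therefore $A_i$ meets $T^jB$.

**Step 4: fixed points.** Put
$$A'=A_{2C},\quad A''=A_{6C+1},\quad B'=B,\quad B''=TB,\quad \psi=T^{-a}F^NU,$$
where $a\in\{4C,4C+1\}$ and $N\ge n+2r$ is large. By (2), the relevant arcs in $\partial^-\ell$ lie in three disjoint intervals:

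| arcs | interval |
|---|---|
| the arc of $A''$ | $(-7C-1,\,-5C-1)$ |
| $\psi\partial^-\ell$ and $\psi T\partial^+\ell_1$ | $(-5C-1,\,-3C)$ |
| the arc of $A'$ | $(-3C,\,-C)$ |

The arcs of $\psi A'$ and $\psi A''$ lie in $\psi\partial^-\ell$. So (D2) gives $A'\cap A''=\emptyset$ and (R1).

The arc of $\psi B''$ lies in $\psi T\partial^+\ell_1$. The arc of $\psi B'$ lies in $\partial^+\ell$, and by (2) it tends to $+\infty$ as $N\to\infty$. For large $N$, (D1) therefore shows that $\psi B'$ and $\psi B''$ miss $B'\cup B''$.

Each of $A',A''$ has the form $R_m^{r+n}$, where
$$m<\ell=\psi\ell_1\ll\psi\ell_2,\qquad m<\psi T\ell_1\ll\psi T\ell_2 .$$
Since $\psi B'=L^{N-r}_{\psi\ell_2}$ and $\psi B''=L^{N-r}_{\psi T\ell_2}$, (D3) completes the proof of (R2).

The positions of the arcs give (R3). By Lemma 1, $\psi$ has a fixed point for both values of $a$. ∎

## 5. Proof of Theorem A

The two alternatives clearly exclude each other. Take a maximal isotopy with fixed set $X$. If every periodic point lies in $X$, the first alternative holds. If a contractible periodic point lies outside $X$, Proposition 4 gives the second.

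It remains to treat a non-contractible periodic point $z$, of period $q$ say. We use §2.3 with $M=S$. The trajectory of $z$ represents $T^p$, where $p\ge1$ and $T\in\pi_1(S)$ is primitive and realized. By Lemma 2, it suffices to find a rich element. **Suppose that no element is rich.**

**Signs.** Let $V$ be realized. Lemma 3 gives a $V$-invariant line $\lambda_V$ disjoint from its image under $\tilde f$. Orient it like the axis of $V$. Set $\epsilon(V)=+1$ if $\tilde f$ pushes it to its left, and $\epsilon(V)=-1$ otherwise. Choose these lines equivariantly, so that $\epsilon$ is invariant under conjugation.

Suppose $V'$ is realized and its axis crosses that of $V$. Some orbit of $\tilde f$ travels from the repelling end of $V'$ to the attracting end. It can pass $\lambda_V$ only in the direction given by $\epsilon(V)$. So $\epsilon(V)$ is the sign of the crossing of the axis of $V$ by the axis of $V'$. Exchanging the roles of $V$ and $V'$ gives
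$$\epsilon(V')=-\epsilon(V).$$
This has two consequences.

- (S1) The axis of a realized element crosses none of its translates. So the element is represented by a simple closed curve.
- (S2) No three realized elements have pairwise non-zero algebraic intersection numbers, since three signs cannot be pairwise opposite.

**Puncturing at $z$.** Put $h=f^q$. By (S1) and the Birman exact sequence [FM, §4.2], the class of $h$ relative to $z$ is a non-zero power of the point-pushing map along a simple loop. It is therefore the multitwist $(D_{c_+}D_{c_-}^{-1})^{\pm p}$, where $c_\pm$ bound an annular neighbourhood of that loop. Since $g\ge2$, these curves are not isotopic in $S\setminus\{z\}$.

Apply Proposition 5 with $P=\{z\}$ and $c=c_+$. Each element $H\in\hat G$ descends to a lift $\bar H$ of a power of $h$ to the universal cover of $S$, and $H\mapsto\bar H$ is a homomorphism. Choose $\ell$ and the generator of its stabilizer so that this generator descends to $T$. Since $\bar F$ commutes with $T$, we have $\bar F=T^e\tilde f^q$ for some $e\in\mathbb Z$.

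In case (I), $T^{es-r}\tilde f^{qs}$ has a fixed point for every reduced $r/s\in J$. So $T$ is rich, with the interval $(J-e)/q$. This is a contradiction.

In case (II), $T^{eN-a}\bar U\tilde f^{qN}$ has a fixed point for two consecutive integers $a$. The corresponding periodic trajectories have homology classes
$$v=(a-eN)[T]-[\bar U]\qquad\text{and}\qquad v+[T],$$
where $a$ is the smaller of the two integers. Any two of the classes $[T]$, $v$, $v+[T]$ have intersection number $\pm[T]\cdot[\bar U]\ne0$. The primitive roots of the three homotopy classes are realized, which contradicts (S2). ∎

## 6. Proofs of Theorem C and the Corollary

**Proof of Theorem C.** Since $N_{mn}(f)\ge N_n(f^m)/m$, we may pass to iterates. We may assume that every iterate has finitely many fixed points, since otherwise $N_n=\infty$ for large $n$. So assume that $f$ preserves orientation and has more than $2g+2$ fixed points.

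Let $P$ be the union of $\operatorname{Fix}(f)$ and one non-fixed periodic orbit. By the Riemann–Hurwitz formula, a non-trivial orientation-preserving homeomorphism of finite order has at most $2g+2$ fixed points. So the class of $f$ relative to $P$ has infinite order.

By (T5), either $N_n(f)$ grows exponentially and we are done, or an iterate $h$ is isotopic relative to $P$ to a non-trivial multitwist. In the latter case, apply Proposition 5.

*Case (I).* We show that distinct fractions in $J$ give distinct orbits of $h$. Let $\psi=T^{-p}F^q$ fix $z$, and let $\psi'=T^{-p'}F^{q'}$ fix $z'$. Suppose $z'=Hz$ with $H\in\hat G$.

The maps $H\psi^{q'}H^{-1}$ and $\psi'^{\,q}$ are lifts of $h^{qq'}$ with a common fixed point, so they are equal. Comparing their periodic points at infinity shows that $H$ preserves $\ell$. Hence $H$ lies in the abelian group $\langle T,F\rangle$, and $p/q=p'/q'$.

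The orbit associated with $p/q$ has period at most $q$. So (T6) gives quadratic growth.

*Case (II).* Let $\tilde w$ be a fixed point of $\psi=T^{-a}F^NU$, and let $w$ be its projection. We claim that $h^N$ has a pseudo-Anosov component relative to $P\cup\{w\}$. By (T5), this gives exponential growth.

Suppose not. Then some $h^{Nm}$ is isotopic relative to $P\cup\{w\}$ to a multitwist $D$. The lift $\tilde D$ to $\mathbb H$ that fixes $\tilde w$ agrees with $\psi^m$ at infinity.

After forgetting $w$, the map $D$ is isotopic to a power of the original multitwist. So one of its curves $c'$ is isotopic to $c$ in $M$, and we may assume that $D(c')=c'$. Let $\ell'$ be the lift of $c'$ with the same ends as $\ell$.

By the last assertion of (II), $\tilde D$ maps a closed side $R'$ of $\ell'$ into its interior. The lines $\tilde D^j\ell'$ are distinct lifts of $c'$, so they form a locally finite family. Hence
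$$\bigcap_{j\in\mathbb Z}\tilde D^jR'=\emptyset,\qquad\bigcup_{j\in\mathbb Z}\tilde D^jR'=\mathbb H .$$
Thus $\tilde D$ has no fixed point, a contradiction. ∎

**Proof of the Corollary.** By Theorem C, we may assume that there are finitely many periodic points. By Le Calvez's theorem quoted in §1, some iterate fixes them all and is isotopic to the identity relative to them. Each has index $\pm1$. Theorem B(b) shows that there are at most $2g-2$ of them, and the Lefschetz formula shows that there are at least $2g-2$. ∎

## 7. Sharpness: proof of Theorem D

We start with an integrable map and destroy its circles of periodic points one at a time. The map stays integrable at each step, so its periodic orbits can be counted exactly.

A *twist cycle of length $k$* for a symplectomorphism $f$ is a disjoint union $V\sqcup fV\sqcup\dots\sqcup f^{k-1}V$ with the following properties. The set $V=f^kV$ is an open annulus, with symplectic coordinates $(x,y)\in\mathbb R/\mathbb Z\times(y_0,y_1)$ in which
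$$f^k(x,y)=(x+\rho(y),y).$$
The derivative $\rho'$ vanishes nowhere, and the range $J$ of $\rho$ is bounded.

Each reduced $p/q\in J$ gives a *resonance*, that is, a cycle of circles consisting of points of minimal period $kq$.

Call $f$ *tame* if $S$ is the disjoint union of

- finitely many twist cycles;
- finitely many periodic orbits that are non-degenerate for all iterates, which we call *isolated*;
- a set containing no periodic point.

For tame $f$, define the finite number
$$Q_n(f)=\#\{\text{isolated orbits of period }n\}+2\,\#\{\text{resonances of period }n\}.$$

### 7.1 The initial map

Represent $a$ by a closed one-form with non-degenerate zeros, including a centre and a saddle. Its symplectic flow has flux $a$.

The non-constant closed orbits of this flow fill finitely many annuli. Each end of such an annulus is a centre or a cycle of saddle connections, and at least one end is of the second kind. In action-angle coordinates, the time-one map is $(x,y)\mapsto(x+\rho(y),y)$, where $\tau=1/|\rho|$ is the period of the flow. The symplectic Morse lemma [CV] gives the standard behaviour at the ends.

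- At a centre, $\rho$ is a smooth function of the enclosed area, up to the centre.
- At a saddle end, let $E>0$ be the absolute energy difference from that end. Then $\tau(E)=-u(E)\log E+v(E)$, where $u,v$ are smooth up to $0$ and $u(0)>0$. So $\rho\to0$, and $\rho'\ne0$ near that end.

Compose the time-one map with that of a Hamiltonian which has the form $K(y)$ on each annulus and vanishes near the saddle ends. This replaces $\rho$ by $\rho+K'$. For a generic small $K$, the new function has finitely many critical points, and its values at these points and at the centres are irrational.

Cutting along the critical circles shows that the resulting map $f_0$ is tame. It has flux $a$ and an elliptic contractible fixed point. By (T6),
$$Q_n(f_0)\sim C_0\,\varphi(n)\quad\text{for some }C_0>0.\tag{3}$$

### 7.2 Removing one resonance

**Lemma 6.** *Let $f$ be tame, fix one of its resonances, and let $\eta>0$. There is a tame Hamiltonian perturbation $f'$, arbitrarily $C^\infty$-close to $f$, such that*
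$$Q_n(f)\le Q_n(f')\le Q_n(f)+\eta\,\varphi(n)\qquad\text{for all }n.$$
*The isolated orbits of $f$ are unchanged, the chosen resonance disappears, and every additional resonance has larger period than the chosen one.*

*Proof.* Let the resonance be $\rho(0)=p/q$, in a twist cycle of length $k$. Assume $\rho'>0$; the other case is symmetric.

Choose a compactly supported cut-off function $\chi(y)\in[0,1]$ equal to $1$ near $0$. Put
$$H_0(y)=\int_0^y\Big(\rho-\frac pq\Big),\qquad H=H_0(y)+\varepsilon\chi(y)\sin^2(\pi qx),\qquad \mathcal R(x,y)=\Big(x+\frac pq,y\Big).$$
Let $\Phi_H$ be the time-one map of $\dot x=\partial_yH$, $\dot y=-\partial_xH$. The map $\Phi_{H_0}^{-1}\Phi_H$ is compactly supported in $V$, and it tends to the identity in $C^\infty$ as $\varepsilon\to0$.

Set $f'=f\circ\Phi_{H_0}^{-1}\Phi_H$. Then $f'^{\,k}=\mathcal R\Phi_H$ on $V$, and $\mathcal R$ commutes with the flow of $H$.

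For small $\varepsilon>0$, the derivative $\partial_yH$ has the sign of $y$. The critical points of $H$ are $q$ minima at level $0$ and $q$ saddles at level $\varepsilon$. They form two orbits of $f'$ of period $kq$. The rest of the level $\{H=\varepsilon\}$ consists of separatrices and contains no periodic point.

*Outside the separatrices.* The set $\{H>\varepsilon\}$ consists of two annuli foliated by graphs over the $x$-circle. On the level $H=E$, the rotation number of $f'^{\,k}$ is $p/q\pm1/\tau(E)$, where $\tau$ is the period of the flow.

Fix $E_0>0$, independent of $\varepsilon$, such that $\chi=1$ on $\{H_0\le2E_0\}$. For $\varepsilon<E\le2E_0$,
$$\tau(E)=\int_0^1\frac{dx}{\big|H_0'\big(y_\pm(E-\varepsilon\sin^2\pi qx)\big)\big|},$$
where $y_\pm$ are the two inverse branches of $H_0$. Since $H_0''>0$, we get $\tau'<0$.

For $E\ge E_0$, the perturbation affects only a compact family of regular levels of $H_0$. So $\tau'\ne0$ there too, for small $\varepsilon$.

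The rotation number tends to $p/q$ at the separatrices and is unchanged near the ends of $V$. We therefore obtain two twist cycles of length $k$, whose ranges are the two components of $J\setminus\{p/q\}$.

*Inside the separatrices.* The set $\{0<H<\varepsilon\}$ consists of $q$ punctured discs, permuted cyclically by $f'^{\,k}$. The return map to one of them is $\Phi_H^q$.

Write $y=\Psi(u)$ near $0$, with $H_0(\Psi(u))=u^2$ and $\Psi'>0$. The even part of $\Psi'$ equals $b(u^2)$ for a smooth positive function $b$. For $0<\mu<1$, parametrize the level $H=\varepsilon\mu$ by
$$u=\sqrt{\varepsilon\mu}\cos s,\qquad\sin\pi qx=\sqrt\mu\sin s .$$
Its period is
$$\tau=\frac1{2\pi q\sqrt\varepsilon}\int_0^{2\pi}\frac{b(\varepsilon\mu\cos^2s)}{\sqrt{1-\mu\sin^2s}}\,ds .$$
The $\mu$-derivative of the integral is
$$\int_0^{2\pi}\left(\frac{\varepsilon\,b'(\varepsilon\mu\cos^2 s)\cos^2s}{\sqrt{1-\mu\sin^2s}}+\frac{b(\varepsilon\mu\cos^2 s)\sin^2s}{2(1-\mu\sin^2s)^{3/2}}\right)ds .$$
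The first term is $O(\varepsilon)$ uniformly in $\mu$, because $\cos^2s\le\sqrt{1-\mu\sin^2s}$. The integral of the second term is bounded below by a positive constant. So $d\tau/d\mu>0$ for small $\varepsilon$. Also $\tau\to\infty$ as $\mu\to1$.

We thus obtain one new twist cycle, of length $kq$. Up to sign, its range is $(0,\alpha)$, where
$$\alpha=q^2\sqrt\varepsilon/b(0).$$
Choose $\varepsilon$ so that $\alpha<1$ is irrational. Both new orbits are then non-degenerate for all iterates, so $f'$ is tame. The additional resonances have periods $kqs$ with $s\ge2$.

*Counting.* The two new isolated orbits contribute to $Q_{kq}$ exactly as much as the resonance they replace. Hence
$$Q_n(f')-Q_n(f)=2\,\#\{r/s\in(0,\alpha)\text{ reduced}: kqs=n\}.$$

By (T6), there is $s_0$ such that, for $s\ge s_0$, the interval $(0,\eta/4)$ contains at most $\eta\varphi(s)/2$ reduced fractions with denominator $s$. Take $\alpha<\min(\eta/4,1/s_0)$, so that no smaller denominator occurs. Since $\varphi(s)\le\varphi(n)$ when $s$ divides $n$, the required bound follows. ∎

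### 7.3 The limit

Starting from $f_0$, construct $f_j$ from $f_{j-1}$ by removing a resonance of least period, with $\eta=2^{-j}$.

There are finitely many resonances of each period, and additional ones have larger period than the one removed. So for each $n$, some $f_{j(n)}$ has no resonance of period at most $n$. The fixed points of its first $n$ iterates are non-degenerate, and $P_n(f_{j(n)})=Q_n(f_{j(n)})$. This non-degeneracy, and the numbers $P_1,\dots,P_n$, persist on a closed $C^1$-neighbourhood of $f_{j(n)}$.

Choose the successive perturbations so small that the $f_j$ stay in the interiors of all neighbourhoods chosen so far, and converge in $C^\infty$ to a symplectomorphism $f$. Then $f$ is strongly non-degenerate and retains the elliptic contractible fixed point of $f_0$. The Hamiltonian group of a closed surface is $C^1$-closed, so $f$ is the time-one map of a symplectic isotopy of flux $a$. Finally,
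$$Q_n(f_0)\le P_n(f)\le Q_n(f_0)+\varphi(n)\qquad\text{for all }n.$$
Together with (3), this proves Theorem D. ∎
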